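\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\lp}{\lessapprox}
\newcommand{\gp}{\gtrapprox}
\newcommand{\Ot}{\tilde{O}}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tol}{tol}

\title{Solving the $p$-Laplacian in $\Ot(n)$ FLOPS without regularity hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe Algorithm NMG (Network Multi Grid), a randomized solver for Euler-Lagrange problems of $p$-Laplace type. For every $1<p<\infty$ and every dimension $d\ge2$, it solves the piecewise linear finite element problem with $n$ unknowns to any polynomially small tolerance in $\Ot(n)$ FLOPS. For $p\ge 2$, elements of any degree are allowed. Nothing is assumed about the solution, and the cost includes all linear solves. The same bound was known for the multigrid barrier method only under smoothness, approximation and reverse H\"older hypotheses on the central path. For each fixed $q\geq2$, our method also computes minimum $\ell_q$-norm flows on arbitrary unweighted graphs with $m$ edges in $\Ot(m)$ FLOPS, improving on the known $m^{1+o(1)}$.
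\end{abstract}

\section{Introduction}

Fix $1<p<\infty$ and $d\ge2$, and let $\Omega\subset(0,1)^d$ be a polyhedral domain. Let $\Lambda:\mathbb{R}^d\to\mathbb{R}$ be continuously differentiable, and assume that for some $\delta_0\ge0$ and $C\ge1$,
\begin{align}
C^{-1}\le\frac{\Lambda(q+r)-\Lambda(q)-\Lambda'(q)[r]}{(\delta_0+|q|+|r|)^{p-2}|r|^2}\le C\quad\text{for all } q \text{ and all } r\ne0. \label{e:structure}
\end{align}
The model case is the {\bf $p$-Laplacian} $\Lambda(q)=|q|^p$, for which $\delta_0=0$; see \cite{BL,DE}.

Let $T_h$ be a quasi-uniform triangulation of $\Omega$ with $n\sim h^{-d}$ nodes. Let $V_h$ be the space of Lagrange elements of degree $\alpha$ that vanish on $\partial\Omega$, and let $u_0$ be a finite element function carrying the Dirichlet data. We wish to minimize
\begin{align}
J_h(u)=\int_\Omega^{(h)}\Lambda(\nabla u)+\int_\Omega fu\qquad\text{over } u\in u_0+V_h. \label{e:problem}
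\end{align}
Here $\int^{(h)}_\Omega$ is obtained from a fixed quadrature rule with positive weights on the reference simplex. We require that no nonzero polynomial of degree at most $2\alpha-2$ vanishes at all the nodes of this rule. This is automatic if $\alpha=1$, or if the rule is exact in degree $4\alpha-4$. The load vector of $f$ is part of the input.

Barrier methods solve the $p$-Laplacian in $\Ot(\sqrt n)$ Newton iterations \cite{L20}, where the tilde hides polylogarithmic factors. Loisel's Algorithm MGB \cite{L23} reduces this to $\Ot(1)$ iterations, and hence to $\Ot(n)$ FLOPS when an $\Ot(n)$ linear solver is available. That theorem allows more general $\Lambda$ than \eqref{e:structure}, but it is conditional. It requires $\alpha\ge d$, smoothness of the continuous central path, an optimal $L^\infty$ error estimate for the discrete central path, and a uniform reverse H\"older inequality for the Hessian of the barrier. These are hypotheses on the unknown solution, and solutions of the $p$-Laplacian often have limited smoothness at reentrant corners and at critical points. Relaxed Ka\v{c}anov iterations \cite{DFTW,BDS} and Schwarz methods \cite{LP} have also been analyzed, but we know of no $\Ot(n)$ estimate for them in the degenerate case.

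A second line of work concerns graphs with $m$ edges. Iterative refinement \cite{AKPS} computes minimum $\ell_q$-norm flows to high accuracy in $\Ot(m^{4/3})$ operations or fewer. The adaptive preconditioning of \cite{KPSW}, which is the method closest to ours, needs $m^{1+O(1/\sqrt q)}$ operations on unweighted graphs. The algorithm of \cite{CKLPPS} handles general convex costs in $m^{1+o(1)}$ operations, with an overhead that is larger than every polylogarithm. Minimum cost flow on planar graphs takes $\Ot(m)$ operations \cite{DGGLPSY}. To our knowledge, no unconditional $\Ot(n)$ bound was known for \eqref{e:problem} with $p\neq2$ and $d\ge3$, and no $\Ot(m)$ bound was known for high accuracy $\ell_q$ flows on general graphs with $2<q<\infty$.

Our algorithm works with {\bf networks}, which are graphs whose edges have either a quadratic energy or an energy that mixes the powers $2$ and $p$. Its basic task is to find a {\bf direction}, that is, an approximate maximizer of a linear form over the vectors of unit energy. Precise definitions are in Section \ref{s:networks}.

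\begin{definition}[Algorithm NMG] \label{d:NMG}
Fix a coarsening ratio $\kappa$ that is polylogarithmic in the problem size. Apply Step 1 to $J_h$.
\begin{enumerate}
\item {\bf Refinement.} To minimize a functional, repeatedly step along a direction for the network that models its Taylor remainder (Lemma \ref{l:refine}). Find these directions by Step 2.
\item {\bf Elimination.} Replace the quadratic edges by a sparse set of nonlinear edges, obtained from Schur complements (Lemma \ref{l:eliminate}). Treat the resulting network by Step 3.
\item {\bf Coarsening.} Build a network that is about $\kappa$ times smaller (Lemmas \ref{l:small p} and \ref{l:large p}). Run an accelerated two-level iteration (Lemma \ref{l:accelerate}), whose coarse problems are solved by Steps 1 and 2.
\end{enumerate}
\end{definition}

We count an arithmetic operation on real numbers, a power, or an evaluation of $\Lambda$ or $\Lambda'$ as one FLOP.

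\begin{theorem}[Cost of Algorithm NMG] \label{t:main}
Assume \eqref{e:structure}, and assume that $\alpha=1$ or $p\ge2$. Let $N\ge\max(n,2)$ be an upper bound for $1/\tol$ and for the absolute values of the nodal values of $u_0$ and of the entries of the load vector. With probability at least $1-1/N$, Algorithm NMG finds $u\in u_0+V_h$ such that $J_h(u)\le\min J_h+\tol$ in
\begin{align}
O(n\log^CN)\text{ FLOPS.}
\end{align}
The constants depend only on $p$, $d$, $\alpha$, $\Lambda$, $\Omega$, the quadrature rule and the quasi-uniformity of $T_h$.
\end{theorem}

In particular, for data of polynomial size, the tolerance $h^{2\alpha}$ used in \cite{L23} is reached in $\Ot(n)$ FLOPS. This is optimal up to logarithms, because the output has about $n$ entries. When $p\le2$, our proof uses no geometry, and so we obtain a second result.

\begin{theorem}[Arbitrary graphs] \label{t:graph}
Fix $2\le q<\infty$. Consider a connected unweighted graph with $m$ edges, any demand vector with zero sum, and $N\ge\max(m,2)$. With probability at least $1-1/N$, one can compute in $O(m\log^CN)$ FLOPS a flow that meets the demands and whose $\ell_q$ norm is at most $1+1/N$ times the minimum. The constants depend only on $q$.
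\end{theorem}

Both theorems are proved in Section \ref{s:analysis}. The reason for the $\Ot(n)$ cost is as follows. Coarsening by a factor $\kappa$ distorts the energy norm by only $\Ot(\kappa^{1/2})$. The accelerated iteration therefore visits the coarse level $\Ot(\kappa^{\beta/2})$ times, where
\begin{align}
\beta=\left(1-\left|\frac1p-\frac12\right|\right)^{-1}<2. \label{e:beta}
\end{align}
For polylogarithmic $\kappa$, the spare factor $\kappa^{1-\beta/2}$ absorbs all the logarithmic losses of one level, so that the finest level dominates the work. This recursion pattern is due to Spielman and Teng \cite{ST} for linear systems, and it was brought to $\ell_q$ problems in \cite{KPSW}. Step 1 is the iterative refinement of \cite{AKPS}. The main new ingredients are the elimination estimate of Lemma \ref{l:cap} and the coarse networks of Section \ref{s:coarse}.

Throughout, $C$ and $c$ are positive constants with the dependencies listed in Theorem \ref{t:main}. We write $X\lesssim Y$ for $X\le CY$, and $X\simeq Y$ for $X\lesssim Y\lesssim X$. We write $X\lp Y$ or $X=\Ot(Y)$ for $X\le CY\log^CN$. {\em These constants never depend on $\kappa$ or on the depth of the recursion.} Replacing $N$ by $CN^2$, we may assume that $N$ is large, that every network has at most $N$ edges, and that all polylogarithmic quantities are at most $N$. We put $p_-=\min(p,2)$, $p_+=\max(p,2)$ and $\chi(t)=|t|^{p-2}t$. A prime on an exponent denotes the H\"older conjugate.

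Section \ref{s:networks} introduces networks and the three graph algorithms that we quote. Section \ref{s:quadrature} reduces \eqref{e:problem} to the computation of directions. Sections \ref{s:eliminate} and \ref{s:coarse} treat elimination and coarsening. Section \ref{s:analysis} analyzes the full algorithm, and Section \ref{s:conclusions} lists what remains open.

\section{Nonlinear networks} \label{s:networks}

For $a,b\in(0,\infty]$, not both infinite, let $\psi_{a,b}$ be the even convex function with $\psi_{a,b}(0)=0$ and
\begin{align}
\psi_{a,b}'(t)=\min(at,bt^{p-1})\quad\text{for } t>0.
\end{align}

\begin{definition}
A {\bf network} is a connected multigraph with a distinguished vertex $0$, the ground, and with parameters $(a_e,b_e)$ on each edge. The other vertices are called free, and vectors $u$ vanish at the ground. The energy of the network is
\begin{align}
E(u)=\sum_e\psi_e(\Delta_eu),\qquad \psi_e=\psi_{a_e,b_e},
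\end{align}
where $\Delta_eu$ is the difference of $u$ across $e$. An edge is {\bf linear} if $b_e=\infty$, and a network is {\bf pure} if it has no linear edges. The weight $\mu_v$ of a free vertex is the sum of $b_e$ over the nonlinear edges at $v$.
\end{definition}

Let $\|u\|_E=\inf\{t>0: E(u/t)\le1\}$, and let $\|\cdot\|_E^*$ be the dual norm. An {\bf $A$-direction} for $(E,g)$ is a vector $u$ such that
\begin{align}
E(u)\le1\quad\text{and}\quad g\cdot u\ge\|g\|_E^*/A.
\end{align}
The radius of $E$ is $R(E)=\max\{\|u\|_\infty:E(u)\le1\}$. For any convex differentiable $\Phi$, we write $D_\Phi(u;\delta)=\Phi(u+\delta)-\Phi(u)-\Phi'(u)[\delta]$.

\begin{lemma} \label{l:calculus}
Let $\psi=\psi_{a,b}$, and let $E$ be a network.
\begin{enumerate}
\item For $t\ge0$, $\min(t^p,t^2)\psi(x)\le\psi(tx)\le\max(t^p,t^2)\psi(x)$. Also, $\psi(x)\simeq x\psi'(x)\simeq\min(ax^2,b|x|^p)$ and $\psi(x+y)\lesssim\psi(x)+\psi(y)$.
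\item If $b<\infty$ and $\tilde a=\min(a,b|x|^{p-2})$, then
\begin{align*}
D_\psi(x;y)\simeq y^2\min(a,b(|x|+|y|)^{p-2})\simeq
\begin{cases}\psi_{\tilde a,b}(y)&\text{if }p<2,\\ \psi_{a,b}(y)+\tilde ay^2&\text{if }p\ge2.\end{cases}
\end{align*}
\item Let $E(u)\lesssim1$ and $t=\|\delta\|_E$. Then $D_E(u;\delta)\gtrsim\min(t^{p_+},t)$. If $t\le1$, then $D_E(u;\delta)\lesssim t^{p_-}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part 1 follows from the formula for $\psi'$. For part 2, insert $\psi''(x)\simeq\min(a,b|x|^{p-2})$ into $D_\psi(x;y)=y^2\int_0^1(1-s)\psi''(x+sy)\,ds$. We have $|x+sy|\le|x|+|y|$, and the reverse inequality holds up to a constant for a fixed proportion of $s\in[0,1/2]$. Moreover, $\int_0^1|x+sy|^{p-2}ds\lesssim(|x|+|y|)^{p-2}$, because $p>1$. These facts give the first equivalence, and the second is immediate.

For part 3, convexity in $\delta$ lets us assume that $t\le1$. Write $\delta=t\xi$ with $E(\xi)=1$. If $p\ge2$, part 2 gives
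\[
t^p\lesssim D_E(u;\delta)\lesssim t^2\sum_e\psi_e(|\Delta_eu|+|\Delta_e\xi|)\lesssim t^2.
\]
If $p<2$, it gives $D_E(u;\delta)\lesssim E(\delta)\le t^p$. For a small constant $c$, the edges with $|\Delta_e\xi|<c|\Delta_eu|$ contribute at most $cE(u)\le1/2$ to $E(\xi)$. Every other edge contributes $\gtrsim t^2\psi_e(\Delta_e\xi)$ to $D_E(u;\delta)$.
\end{proof}

We quote three randomized algorithms for graphs with $m$ edges. As usual, their logarithmic factors may be taken in terms of $N$, and each call then fails with probability at most $N^{-4}$. A grounded Laplacian is a weighted graph Laplacian with the row and column of the ground removed.

\begin{itemize}
\item[(S)] {\bf Linear solves} \cite{ST,KS}. A system whose matrix is a nonsingular grounded Laplacian can be solved with relative error $\epsilon$ in the energy norm in $\Ot(m\log(2/\epsilon))$ FLOPS.
\item[(C)] {\bf Schur complements} \cite[Theorem 2.3]{DKPRS}. Let $S$ be the Schur complement of a Laplacian onto $k$ vertices, and let $0<\eta\le1/2$. In $\Ot(m\eta^{-2})$ FLOPS one can find a Laplacian $H$ on these vertices, with $\Ot(k\eta^{-2})$ edges, such that $(1-\eta)S\preceq H\preceq(1+\eta)S$.
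\item[(X)] {\bf Boundary-linked expanders} \cite[Section 4]{GRST}. There is a number $\Theta\lp1$ with the following property. Consider an unweighted multigraph, possibly with loops, whose degrees sum to $\vol$, and let $\kappa\geq2$. In $\Ot(\kappa\vol)$ FLOPS one can partition the vertices into clusters as follows. Let $\out(v)$ count the edges at $v$ that are cut by the partition, and put $w(v)=\deg(v)+(\kappa/\Theta)\out(v)$. Then $\sum_v\out(v)\le\Theta\vol/\kappa$. Moreover, whenever a cluster is split into sets $X_1,X_2$, at least $\min(w(X_1),w(X_2))/(2\kappa)$ edges join $X_1$ to $X_2$.
\end{itemize}

In the notation of \cite{GRST}, each cluster $U_i$ makes $G[U_i]^{\alpha/\phi_i}$ a $\phi_i$-expander, with $\phi_i\ge1/\kappa$ and $\alpha\geq1/\Theta$. The last assertion of (X) follows because the degree of $v$ in that graph is at least $\max(\deg(v),\alpha\out(v)/\phi_i)$.

The next lemma is a form of Cheeger's inequality; compare \cite{Mat} for pure powers.

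\begin{lemma} \label{l:cheeger}
Let $X$ be a cluster from (X), let $u$ be a function on $X$, and let $\bar u$ be a median of $u$ for the measure $w$. For every $\psi=\psi_{a,b}$,
\begin{align}
\sum_{v\in X}w(v)\psi(u_v-\bar u)\lesssim\sum_{e\subset X}\psi(\kappa\Delta_eu).
\end{align}
\end{lemma}
\begin{proof}
Put $r=(u-\bar u)_+$, and let $r_e$ be the larger of its values at the ends of $e$. For $t\ge0$, the set $\{\psi(r)>t\}$ has at most half the measure of $X$. We apply (X) to these sets and integrate in $t$ to find
\[
\sum_vw(v)\psi(r_v)\le2\kappa\sum_e|\Delta_e\psi(r)|\le2\sum_e\psi'(r_e)\,\kappa|\Delta_eu|.
\]
For $s,t\geq0$, we have $\psi'(s)t\le\psi(s)/4+C\psi(t)$, as one sees by distinguishing $t\le cs$ from $t>cs$. Since $\sum_e\psi(r_e)\le\sum_vw(v)\psi(r_v)$, the first term can be absorbed. The negative part is treated in the same way.
\end{proof}

{\bf Normalization.} If all edges are linear, then (S) gives a $2$-direction. In general, define $t_e>0$ by $\psi_e(t_e)=1$, and consider the linear network with conductances $t_e^{-2}$. Its norm is within a factor $O(m)$ of $\|\cdot\|_E$, since either unit ball forces $|\Delta_eu|\lesssim t_e$ on every edge. One linear solve thus locates $\|g\|_E^*$ within a polynomial factor. By trying $O(\log N)$ multiples of $g$ and keeping the best feasible output, we may assume that
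\begin{align}
4\le\|g\|_E^*\le8. \label{e:normal}
\end{align}
All our loops have a priori bounds on their lengths, so the incorrect trials do no harm.

\section{Quadrature and residual networks} \label{s:quadrature}

When $p=2$, every network can be regarded as linear, and only the present section and (S) are needed. For other values of $p$, the recursion stays within the following class.

\begin{definition} \label{d:admissible}
For $p<2$, a network is {\bf admissible} if $b_e=1$ on every nonlinear edge. Its {\bf size} is the number of nonlinear edges.

For $p>2$, a network is {\bf admissible} if the following hold.
\begin{enumerate}
\item Its free vertices are the interior Lagrange nodes, of degree $1$ or $\alpha$, of a quasi-uniform mesh $T_h$ in the unit cube, with $h\le1$. The boundary nodes are identified with the ground.
\item For each element, every two of its nodes are joined by an edge with parameters $(\infty,1)$. We denote the energy of these edges by $E_{T_h}$.
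\item We have $\mu_v\lp1$, and there are $\Ot(h^{-d})$ nonlinear edges.
\end{enumerate}
Its {\bf size} is $h^{-d}$, or $0$ if there are no free vertices.
\end{definition}

Linear edges are unrestricted in both cases. For $\theta>0$, the energy $\theta^{-1}E(\theta^{1/p}\,\cdot)$ is that of a network with the same parameters $b_e$, so this rescaling preserves admissibility and size. By Lemma \ref{l:calculus}, if $E$ is admissible, then $D_E(u;\cdot)\simeq E_u$ for an admissible network $E_u$ of the same size, with at most twice as many edges. The same holds for our discrete functional.

\begin{lemma} \label{l:fem}
Under the hypotheses of Theorem \ref{t:main}, for each $u\in u_0+V_h$ there is an explicit network $E_u$, admissible if $p\neq2$, with $O(n)$ edges and size $O(n)$, such that
\begin{align}
D_{J_h}(u;\delta)\simeq h^{d-p}E_u(\delta)\quad\text{for all }\delta\in V_h.
\end{align}
\end{lemma}
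\begin{proof}
Let $K\in T_h$ have quadrature nodes $x_k$, and let $\|\cdot\|_K$ be the supremum norm on $K$. By \eqref{e:structure}, the contribution of $K$ is comparable to
\begin{align*}
h^d\sum_k(\delta_0+|\nabla u(x_k)|+|\nabla\delta(x_k)|)^{p-2}|\nabla\delta(x_k)|^2
\simeq h^d(\delta_0+\|\nabla u\|_K+\|\nabla\delta\|_K)^{p-2}\|\nabla\delta\|_K^2.
\end{align*}
This equivalence is trivial if $\alpha=1$. If $p\ge2$, it follows from
\[
\max_k|q(x_k)|^{p-2}|r(x_k)|^2\gtrsim\|q\|_K^{p-2}\|r\|_K^2
\]
for vector polynomials $q,r$ of degree $\alpha-1$. This in turn holds by compactness on the reference simplex, because a product of nonzero components of $q$ and $r$ cannot vanish at every node.

Next, $h\|\nabla\delta\|_K$ is comparable to the largest difference between two nodal values of $\delta$ on $K$. Put $\tau_K\simeq h(\delta_0+\|\nabla u\|_K)$. The contribution of $K$ is then comparable to $h^{d-p}\sum_e(\tau_K+|\Delta_e\delta|)^{p-2}(\Delta_e\delta)^2$, where $e$ runs over the pairs of nodes of $K$. For $p<2$, we give $e$ the parameters $(\tau_K^{p-2},1)$. For $p\geq2$, we use two parallel edges $(\infty,1)$ and $(\tau_K^{p-2},\infty)$, omitting the second if its conductance is zero.
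\end{proof}

\begin{lemma}[Refinement] \label{l:refine}
Let $\Phi$ be convex, with $D_\Phi(u;\cdot)\simeq E_u$ for a network $E_u$ at each $u$. Let $\epsilon,\epsilon_0\in[N^{-C},N^C]$, and suppose that we have a point with $\Phi-\min\Phi\le\epsilon_0$. Then we can find a point with $\Phi-\min\Phi\le\epsilon$ by a descent method that uses $\Ot(A^{p_-'})$ evaluations of $\Phi$ and $\Phi'$, and as many $A$-directions for networks $\theta^{-1}E_u(\theta^{1/p}\,\cdot)$ with $\epsilon/2\le\theta\le\epsilon_0$.
\end{lemma}
\begin{proof}
Let $g=-\Phi'(u)$, let $u+\delta^*$ be the minimizer, and let $\epsilon_u>\epsilon$ be the current gap. Then $g\cdot\delta^*\ge\epsilon_u+cE_u(\delta^*)$. Take $\theta\in[\epsilon_u/2,\epsilon_u]$. The vector $\delta=\min(1,\theta/E_u(\delta^*))\,\delta^*$ satisfies $E_u(\delta)\le\theta$ and $g\cdot\delta\gtrsim\theta$. An $A$-direction for the rescaled network therefore gives a vector $\delta$ with $E_u(\delta)\le\theta$ and $g\cdot\delta\gtrsim\theta/A$. For $0\le t\le1$,
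\[
\Phi(u+t\delta)\le\Phi(u)-ct\theta/A+Ct^{p_-}\theta.
\]
A step $t\simeq A^{-1/(p_--1)}$ lowers $\Phi$ by $\gtrsim A^{-p_-'}\epsilon_u$. In each iteration we try all dyadic $\theta$ and keep the best point. Then $O(A^{p_-'}\log N)$ iterations suffice.
\end{proof}

\section{Elimination of the linear edges} \label{s:eliminate}

Let $L$ be a grounded Laplacian, possibly singular. Let $I$ be a set of at most $2N$ {\bf terminals}, each attached to a free vertex, and let $(Bu)_i$ be the value of $u$ at the vertex of terminal $i$. We assume that $L+B^TB$ is positive definite. We begin with a semilinear problem, for which the maximum principle gives a fast solver.

\begin{lemma} \label{l:semilinear}
Let $u^*$ minimize $\frac12u^TLu+\frac1p\|Bu-y\|_p^p-g\cdot u$. Suppose that $U\ge N$ bounds $\|y\|_\infty$, $\|Bu^*\|_\infty$ and $(u^*)^TLu^*$. With $O(\log U)$ calls to (S), each of accuracy $U^{-C}$, we can find $u$ such that
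\[
(u-u^*)^TL(u-u^*)+\|B(u-u^*)\|_\infty\le1/U.
\]
\end{lemma}
\begin{proof}
Suppose that we know $x$ with $\|x-Bu^*\|_\infty\le\lambda$. Initially, $x=0$ and $\lambda=U$. We show how to halve $\lambda$. Put $\chi_\lambda(t)=t\max(|t|,\lambda/8)^{p-2}$, so that
\[
\chi(t-\lambda/8)\le\chi_\lambda(t)\le\chi(t+\lambda/8).
\]
Let $u^\lambda$ solve $Lu+B^T\chi_\lambda(Bu-y)=g$. Then $u^*\pm\lambda/8$ are a supersolution and a subsolution of this equation, and hence $\|u^\lambda-u^*\|_\infty\le\lambda/8$.

For $|t-x_i|\le3\lambda$, the slope of $\chi_\lambda(t-y_i)$ lies in $[c\Sigma_i,\Sigma_i]$, where $\Sigma_i=C(|x_i-y_i|+\lambda)^{p-2}$. Let $\Sigma$ be the diagonal matrix of these numbers. Starting from $\xi=x$, we iterate
\begin{align}
(L+B^T\Sigma B)u=g+B^T(\Sigma\xi-\chi_\lambda(\xi-y)),\qquad\xi\leftarrow Bu. \label{e:monotone}
\end{align}
While $\|\xi-x\|_\infty\le3\lambda$, we have $(L+B^T\Sigma B)(u-u^\lambda)=B^T\tilde\Sigma(\xi-Bu^\lambda)$ for a diagonal matrix with $0\le\tilde\Sigma\le(1-c)\Sigma$. By the maximum principle,
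\[
\|u-u^\lambda\|_\infty\le(1-c)\|\xi-Bu^\lambda\|_\infty.
\]
The initial error is at most $9\lambda/8$, so the iterates stay within $9\lambda/4$ of $x$. After $O(1)$ steps, they are within $\lambda/4$ of $Bu^*$.

By \eqref{e:monotone}, $(L+B^T\Sigma B)(u-u^*)=B^Tr$ with $|r_i|\lesssim\Sigma_i\lambda$. Hence the energy of $u-u^*$ for this matrix is $O(\lambda^2\sum_i\Sigma_i)$. This is at most $1/(4U)$ once $\lambda=U^{-C}$, at which point we stop. Finally, all the numbers $\Sigma_i$ lie in $[U^{-C},U^C]$ and all the energies are at most $U^C$. Solves of polynomial accuracy in $U$ therefore perturb these estimates by negligible amounts.
\end{proof}

For $\omega>0$, define $S_\omega$ by $y^TS_\omega y=\min_u\left(u^TLu+\omega\|Bu-y\|_2^2\right)$. Explicitly,
\begin{align}
S_\omega=\omega-\omega^2B(L+\omega B^TB)^{-1}B^T. \label{e:schur}
\end{align}
This is a Schur complement of a Laplacian. It is thus a grounded Laplacian on $I$, and $S_\omega\preceq\omega$. Let $H_\omega$ be its approximation from (C), computed on each connected component. The weighted degree of a terminal in $H_\omega$ is at most $2\omega$. We give an edge of $H_\omega$ with conductance $c_e$ the parameters
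\begin{align}
a_e=c_e,\qquad b_e=\begin{cases}1&\text{if }p<2,\\ c_e/(2\omega)&\text{if }p>2.\end{cases}
\end{align}
In both cases, $b_e\ge c_e/(2\omega)$. Let $G(y)$ be the total energy of these edges, as $\omega$ runs over the powers of $2$ in $[N^{-C},N^C]$. The next lemma shows that $G$ can stand in for $L$.

\begin{lemma} \label{l:cap}
For a suitable accuracy $\eta\gp1$ in (C), we have $G(Bu)\lp u^TLu$ for all $u$. Moreover, if $G(y)\le1$, then
\begin{align}
\min_u\left(\tfrac12u^TLu+\tfrac1p\|y-Bu\|_p^p\right)\lp1. \label{e:extension}
\end{align}
\end{lemma}
\begin{proof}
The first claim holds because each $\omega$ contributes at most $\frac12(Bu)^TH_\omega Bu\le u^TLu$. For the second, assume $G(y)\le1$ and put
\[
\Gamma(\theta)=\min_u\left(\tfrac12u^TLu+\tfrac\theta p\|y-Bu\|_p^p\right).
\]
We must show that $\Gamma(1)\lp1$.

{\em Choice of scales.} First take $\omega\simeq1/N$. On each edge of $H_\omega$, either $c_e(\Delta_ey)^2\lesssim\psi_e(\Delta_ey)$ or $|\Delta_ey|\lesssim1$. The conductances of $H_\omega$ sum to $O(1)$, so $y^TS_\omega y\lesssim1$. Thus some $u$ has $u^TLu\lesssim1$ and $\|y-Bu\|_2^2\lesssim N$. It follows that $\Gamma(\theta_0)\lesssim1$ for $\theta_0=N^{-1-p}$, and that $\Gamma(1)\le\Gamma(\theta_0)/\theta_0\le N^C$.

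We may assume that $\Gamma(1)\ge2\Gamma(\theta_0)+1$. Let $u$ be the minimizer in $\Gamma(\theta)$, and let $r=y-Bu$, so that $\Gamma'(\theta)=\|r\|_p^p/p$. Integrating $\Gamma'$ over $[\theta_0,1]$, we see that for some $\theta$ in this interval,
\[
\Pi:=\theta\|r\|_p^p\gp\Gamma(1)\geq\tfrac12u^TLu.
\]
Fix this $\theta$. Since $1\lp\|r\|_p^p\le N^C$, there is a dyadic $\lambda\in[N^{-C},N^C]$ such that
\begin{align}
X=\{i:|r_i|>\lambda\}\quad\text{and}\quad\sigma=\theta\lambda^{p-1}|X|\quad\text{satisfy}\quad\Pi\lp\lambda\sigma\le\Pi.
\end{align}
Put $\varrho=4\Pi/(\lambda\sigma)\lp1$, and let $\omega$ be the least power of $2$ above $2p\varrho^p\theta\lambda^{p-2}$. Then $\omega\lp\theta\lambda^{p-2}$ and $\omega\lambda|X|\lp\sigma$. We write $S=S_\omega$ and $H=H_\omega$. Let $z$ be the sign of $r$ on $X$ and zero elsewhere. Let $[t]_s$ denote the truncation of $t$ to $[-s,s]$.

{\em Testing $S$.} The minimizer satisfies $Lu=B^Tj$ with $j=\theta\chi(r)$. By \eqref{e:schur}, $SBu=j-Sj/\omega$, and so
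\[
Sy=j+S(r-j/\omega)=j+S\varphi(r)-S\tilde j/\omega,
\]
where $\varphi(t)=t-\theta\chi([t]_{\varrho\lambda})/\omega$ and $\tilde j=j-\theta\chi([r]_{\varrho\lambda})$.

The function $\varphi$ is odd, it is nondecreasing on $[\lambda,\infty)$, and $|\varphi|\le\varphi(\lambda)$ on $[-\lambda,\lambda]$. Indeed, for $p>2$ it is nondecreasing everywhere by the choice of $\omega$. For $p<2$, it is convex on $[0,\varrho\lambda]$, with $\varphi(\lambda)\ge\lambda/2$ and $\varphi\ge-\lambda/2$ on $[0,\lambda]$. Consequently $\Delta_ez\,\Delta_e\varphi(r)\ge0$ on every edge, and $z^TS\varphi(r)\ge0$. We also have $z\cdot j\ge\sigma$, $\|Sz\|_\infty\le2\omega$ and $\|\tilde j\|_1\le\Pi/(\varrho\lambda)=\sigma/4$. Hence
\begin{align}
z^TSy\ge\sigma/2.
\end{align}

{\em Testing $H$.} For $0<\delta<1$, split $r=r_1+r_2+r_3$ with $r_1=[r]_{\delta\lambda}$ and $r_3=r-[r]_{\lambda/\delta}$. The absolute row sums of $H-S$ are at most $6\omega$. Thus,
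\begin{align*}
|z^T(H-S)r_1|&\le6\omega|X|\delta\lambda\lp\delta\sigma,\\
|z^T(H-S)r_3|&\le6\omega\|r_3\|_1\le6\omega(\delta/\lambda)^{p-1}\Pi/\theta\lp\delta^{p-1}\sigma.
\end{align*}
Choose $\delta\gp1$ so that these two terms sum to at most $\sigma/8$. For the remaining part of $y$, we use
\begin{align*}
z^TSz&\le\omega|X|\lp\sigma/\lambda,\\
(Bu)^TSBu&\le u^TLu\lp\lambda\sigma,\\
r_2^TSr_2&\le\omega(\lambda/\delta)^2\,\Pi/(\theta(\delta\lambda)^p)\lp\lambda\sigma.
\end{align*}
Since $-\eta S\preceq H-S\preceq\eta S$, these give $|z^T(H-S)(Bu+r_2)|\lp\eta\sigma$. None of the implied constants depends on $y$ or $\eta$, so a fixed $\eta\gp1$ makes this at most $\sigma/8$. We conclude that $z^THy\ge\sigma/4$.

{\em Conclusion.} The edges of $H$ that meet $X$ have total conductance at most $2\omega|X|$. Put $t=\sigma/(32\omega|X|)\gp\lambda$. The edges with $|\Delta_ey|\le t$ contribute at most $\sigma/8$ to $z^THy$. The other edges therefore satisfy $\sum c_e|\Delta_ey|\ge\sigma/16$. On each of them, because $\theta\le1$,
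\[
\psi_e(\Delta_ey)\gtrsim c_e|\Delta_ey|\min(t,t^{p-1}/\omega)\gp\lambda c_e|\Delta_ey|.
\]
Summing, we obtain $1\ge G(y)\gp\lambda\sigma\gp\Gamma(1)$.
\end{proof}

\begin{lemma}[Elimination] \label{l:eliminate}
Let $E$ be an admissible network of size $s$ with $m$ edges, and assume $\log R(E)\lp1$. There is a pure admissible network $\hat E$ of size $\Ot(s)$, with $R(\hat E)\lp1+R(E)$, that has the following property. For some $A\lp1$, an $A$-direction for $E$ can be computed with $\Ot(m)$ FLOPS and $O(\log N)$ computations of $8$-directions for $\hat E$. This count includes the construction of $\hat E$.
\end{lemma}
\begin{proof}
We may assume $s>0$. Let $L$ be the Laplacian of the linear edges. For $p>2$, use one terminal for each free vertex. For $p<2$, use one terminal for each free end of each nonlinear edge. Move the nonlinear edges to the terminals, and call their energy $E_0$. Then $E(u)=\frac12u^TLu+E_0(Bu)$ and $E_0(r)\lp\|r\|_p^p$.

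Put $\hat E=E_0+G$. It has $\Ot(s)$ edges, and for $p>2$ each $\mu_v$ has increased by $O(\log N)$. Let $u_y$ be the minimizer in \eqref{e:extension}. Lemma \ref{l:cap} gives
\begin{align}
\hat E(Bu)\lp E(u),\qquad\hat E(y)\le1\implies E(u_y)+\|y-Bu_y\|_p^p\lp1. \label{e:both ways}
\end{align}
This proves the bound on the radius, and in particular $\hat E$ is connected.

Assume \eqref{e:normal}. Let $z$ minimize $\frac12z^TLz+\frac1p\|Bz\|_p^p-g\cdot z$, and put $j=\chi(Bz)$. Then
\[
g=Lz+B^Tj,\qquad\zeta:=g\cdot z=z^TLz+\|j\|_{p'}^{p'},\qquad E(z)\lp\zeta.
\]
Since $\zeta\le8\max(1,E(z)^{1/p_-})$, we have $\zeta\lp1$ and $E(z)\lp1$. Let $y$ be an $8$-direction for $(\hat E,j)$. Divide each of $z$ and $u_y$ by its energy if that exceeds $1$, and return the better of the two.

If $\zeta\ge\zeta_0$ for a threshold $\zeta_0\gp1$, then $z$ gives the required direction. Suppose that $\zeta<\zeta_0\le1$. There is a vector $u$ with $E(u)\le1$ and $g\cdot u\ge4$, and then $j\cdot Bu\ge4-\sqrt{2\zeta}\ge2$. By \eqref{e:both ways}, $\|j\|^*_{\hat E}\gp1$, so $j\cdot y\gp1$. Furthermore,
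\[
g\cdot u_y=j\cdot y+z^TLu_y-j\cdot(y-Bu_y)\ge j\cdot y-\Ot(\zeta_0^{1/2}+\zeta_0^{1/p'}).
\]
For a suitable $\zeta_0\gp1$, we thus have $g\cdot u_y\gp1$, as required.

We compute $z$ and $u_y$ by Lemma \ref{l:semilinear}, with $U=(N+R(E))^C$. The resulting errors are below $1/N$ in the norm of $E$. The error in $j$ is below $1/N$ in the dual norm of $\hat E$, by the bound on $R(\hat E)$. Such errors do not affect the argument.
\end{proof}

\section{Coarse networks} \label{s:coarse}

In this section, $E$ is pure and admissible, of size $s>0$, and $\kappa\ge4\Theta$ is an integer. Define the {\bf mass}
\begin{align}
M(r)=\sum_{v\ne0}\mu_v|r_v|^p,\quad\text{so that}\quad E(r)\lesssim M(r).
\end{align}
Errors of moderate mass can be removed by pointwise smoothing. The coarse network must account for everything else.

\begin{definition}
A {\bf $(\gamma,Z)$-coarsening} of $E$ consists of a network $E'$ and a linear map $P$ such that:
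\begin{enumerate}
\item[(a)] if $E'(y)\le1$, then $E(Py)\le1$;
\item[(b)] if $E(u)\le1$, then $M(u-\gamma Py)\le Z$ for some $y$ with $E'(y)\le1$.
\end{enumerate}
We call it {\bf good} if $1\le\gamma\lp\kappa^{1/2}$ and $1\le Z\lp\kappa^{1+p/2}$, if $E'$ is admissible with $\Ot(s)$ edges and size $\Ot(s/\kappa)$, and if $P$ and $P^T$ can be applied in $O(s)$ FLOPS.
\end{definition}

\subsection{The case $p<2$}

Here we make most of the edges linear. Which edges are strong depends on the amplitude of $u$, so we use one partition for each dyadic amplitude. In the proof, the partitions are combined by successive truncations, in the spirit of Lepski's method in statistics \cite{Lep}.

\begin{lemma} \label{l:small p}
If $p<2$, a good coarsening with $R(E')\le2R(E)$ can be computed in $\Ot(\kappa^2s)$ FLOPS.
\end{lemma}
\begin{proof}
Replacing each $a_e$ by $\min(a_e,s)$ lowers $E$ by at most $s\cdot s^{-p/(2-p)}\le1$. At the cost of halving $P$ and doubling $\gamma$, we may therefore assume that $a_e\le s$. Let $\tau_e=a_e^{-1/(2-p)}$ be the point at which $\psi_e$ changes its power. The {\em levels} are the powers of two $\lambda\in[\lambda_0,\lambda_1]$, where $\lambda_0\simeq s^{-1/(2-p)}$ is at most $s^{-1/(2-p)}$, and $\lambda_1\simeq N^C$. Thus $\lambda_0\le\tau_e$ and $s\lambda_0^p\le1$. Put
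\[
c_e^\lambda=\min(1,a_e\lambda^{2-p}),\quad\text{so that}\quad\psi_e(\lambda)\simeq c_e^\lambda\lambda^p\quad\text{and}\quad c_e^\lambda\psi_{\lambda^{p-2},1}\le\psi_e.
\]
In this proof the ground is treated like the other vertices, and we give it the weight $\mu_0=\deg(0)+s$. The weights then sum to $3s$.

{\em Construction.} Put $\nu=\lfloor\kappa/(2\Theta)\rfloor$. We process the levels in decreasing order. At level $\lambda$, form a multigraph with $\lfloor\kappa c_e^\lambda\rfloor$ copies of each edge $e$. Add loops until $v$ has degree $\kappa\mu_v+\nu\out^{2\lambda}(v)$, where $\out^{2\lambda}$ comes from the preceding level, and is zero if $\lambda=\lambda_1$. Apply (X) to this multigraph.

The volumes satisfy $\vol^\lambda\le3\kappa s+\vol^{2\lambda}/2$, and hence $\vol^\lambda\le6\kappa s$. Thus at most $3\Theta s$ copies are cut at each level. Call $e$ {\em cut at level $\lambda$} if its ends lie in different clusters. Let $F$ be the set of edges $e$ that are cut at some level $\lambda\ge\tau_e$. Such an edge has $\kappa$ copies at that level, so $|F|\lp s/\kappa$. Define $E'$ by setting $b_e=\infty$ for $e\notin F$, and let $P$ be the identity. Since $E\le E'$, property (a) and the bound on the radius hold.

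{\em Bad vertices.} To prove (b), let $E(u)\le1$ and put $x=u/\sqrt\kappa$, so that $E(\kappa x)\le\kappa$. On each cluster of level $\lambda$, let $\bar x^\lambda$ be the median of $x$ from Lemma \ref{l:cheeger}. Put $X_\lambda=\{v:|x_v-\bar x_v^\lambda|>\lambda\}$ and $X_{\lambda_0/2}=\emptyset$. The measure $w$ in (X) is at least $\kappa\mu+\nu(\out^\lambda+\out^{2\lambda})$. Lemma \ref{l:cheeger} with $\psi=\psi_{\lambda^{p-2},1}$ gives $\lambda^pw(X_\lambda)\lesssim\kappa E(\kappa x)\le\kappa^2$. Hence
\begin{align}
\lambda^p\mu(X_\lambda)\lesssim\kappa\quad\text{and}\quad\lambda^p(\out^\lambda+\out^{2\lambda})(X_\lambda)\lp\kappa. \label{e:bad}
\end{align}
In particular, $X_{\lambda_1}$ and $X_{\lambda_1/2}$ are empty.

Call an edge {\em charged at level $\lambda$} if it is cut at level $\lambda$ and meets $X_\lambda\cup X_{\lambda/2}$. We apply \eqref{e:bad} at the levels $\lambda$ and $\lambda/2$, and use $\kappa c_e^\lambda\le\lfloor\kappa c_e^\lambda\rfloor+1$, to find
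\begin{align}
\sum_{e\text{ charged at }\lambda}\psi_e(\lambda)\lp1. \label{e:charged}
\end{align}

{\em Combining the levels.} Put $y^{\lambda_0}=\bar x^{\lambda_0}$. For increasing $\lambda$, let $y_v^\lambda$ be the point of $[\bar x_v^\lambda-3\lambda,\bar x_v^\lambda+3\lambda]$ that is nearest to $y_v^{\lambda/2}$. Finally, put $y=y^{\lambda_1}$. If $v\notin X_\lambda\cup X_{\lambda/2}$, then
\[
|y_v^{\lambda/2}-\bar x_v^\lambda|\le3\lambda/2+\lambda/2+\lambda=3\lambda,
\]
so $y_v^\lambda=y_v^{\lambda/2}$. Let $\lambda$ be the largest level with $v\in X_\lambda$, or $\lambda_0/2$ if there is none. Then $y_v=y_v^{2\lambda}$, and so $|y_v-x_v|\le8\lambda$. By \eqref{e:bad},
\begin{align}
\sum_v\mu_v|y_v-x_v|^p\lp\kappa. \label{e:mass}
\end{align}

Now suppose that $e$ is not charged at level $\lambda$. If $e$ is not cut, then its two ends are projected onto the same interval. If $e$ is cut, then neither end moves, and $|\Delta_e\bar x^\lambda|\le|\Delta_ex|+2\lambda$. In both cases,
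\[
|\Delta_ey^\lambda|\le|\Delta_ex|+8\lambda,\quad\text{and}\quad|\Delta_ey^\lambda|\le|\Delta_ey^{\lambda/2}|\ \text{ if }\lambda>\lambda_0.
\]
Let $\lambda$ be the largest level at which $e$ is charged, or $\lambda_0/2$ if there is none. It follows that $|\Delta_ey|\le|\Delta_ex|+16\lambda$. By \eqref{e:charged}, $E(y)\lp1$.

Next, let $e\notin F$. If $\tau_e\le\lambda_1$, let $\lambda\le2\tau_e$ be the first level that is at least $\tau_e$. The edge is not cut at this level or at any higher one, so $|\Delta_ey|\le|\Delta_ey^\lambda|\le6\lambda\le12\tau_e$. If $\tau_e>\lambda_1$, then $\psi_e(\Delta_ex)\le1$ gives $|\Delta_ex|\le\tau_e$, and so $|\Delta_ey|\le17\tau_e$. In both cases, $a_e(\Delta_ey)^2\lesssim\psi_e(\Delta_ey)$. Thus $E'(y)\lp1$.

We now subtract the constant $y_0$ from $y$. This does not change the energies. It preserves \eqref{e:mass} up to a constant, because $x_0=0$ and $\mu_0\ge s$. Then $M(u-\sqrt\kappa\,y)\lp\kappa^{1+p/2}$. Dividing $y$ by the polylogarithmic bound for $E'(y)$, we obtain (b) with $\gamma\lp\sqrt\kappa$.
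\end{proof}

\subsection{The case $p>2$}

Here the mesh edges provide a Poincar\'e inequality, and we can aggregate vertices geometrically. The other edges may have long range, so they must be sparsified. Expander decompositions were first used for sparsification by Spielman and Teng \cite{ST2}.

\begin{lemma} \label{l:large p}
If $p>2$, a good coarsening can be computed in $\Ot(s)$ FLOPS. The bounds in item 3 of Definition \ref{d:admissible} for $E'$ do not depend on those for $E$.
\end{lemma}
\begin{proof}
Put $h'=1/\lceil1/(\sqrt\kappa\,h)\rceil$ and $\nu=(h'/h)^d$. Let $T'$ be the standard uniform triangulation of the unit cube with spacing $h'$, with linear elements. Either $T'$ has no interior nodes, or $(h')^{-d}\lesssim\kappa^{-d/2}s\le s/\kappa$. Let $\pi(v)$ be a node of $T'$ nearest to the free vertex $v$. Put $\pi(0)=0$ and $P_0y=y\circ\pi$.

{\em Approximation.} Extend the finite element function $u$ by zero. For each node $z$ of $T'$, let $B_z$ be the ball of radius $Ch'$ about $z$. Let $\bar u_z$ be the mean of $u$ on $B_z$ if $z$ is interior, and let $\bar u_z=0$ otherwise. In the second case, $u$ vanishes on half of $B_z$. The Poincar\'e and Friedrichs inequalities give $\|u-\bar u_z\|_{L^p(B_z)}\lesssim h'\|\nabla u\|_{L^p(B_z)}$.

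The ball $B_z$ contains every fine element that has a node $v$ with $\pi(v)=z$. Neighboring balls overlap in a volume $\gtrsim(h')^d$, and each point lies in $O(1)$ balls. By the equivalence of norms on polynomials,
\[
h^d\sum_v|u_v-\bar u_{\pi(v)}|^p+(h')^dE_{T'}(\bar u)\lesssim(h')^p\|\nabla u\|_{L^p}^p\simeq(h')^ph^{d-p}E_{T_h}(u).
\]
Since $h'/h\le\sqrt\kappa$ and $\mu_v\lp1$, we have
\begin{align}
M(u-P_0\bar u)+\nu E_{T'}(\bar u)\lp\kappa^{p/2}E(u). \label{e:poincare}
\end{align}

{\em Sparsification.} The function $y\mapsto E(P_0y)$ is the energy of a multigraph on the nodes of $T'$, with vertex weights $\Ot(\nu)$. Delete its loops and the edges with $\min(a_e,b_e)<N^{-C}$. Lower each $a_e$ to at most $N^C$. For $\|y\|_\infty\le N$, these changes alter the energy by at most $1$. Round the parameters down to powers of two. The edges now fall into $O(\log^2N)$ classes, each with a single function $\psi$.

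Apply (X) to each class, with $2\Theta$ in place of $\kappa$. At most half of the edges are cut, and we repeat the procedure on those, $O(\log N)$ times in all. Consider one of the resulting clusters $X$, and let $d_v$ be the number of its edges at $v$. By Lemma \ref{l:cheeger} and Lemma \ref{l:calculus}, its energy is within a polylogarithmic factor of
\begin{align}
\min_t\sum_{v\in X}d_v\psi(y_v-t). \label{e:star}
\end{align}
Put $k=\sum_vd_v$, and assign to each $v$ an interval of $d_v$ consecutive labels in $\mathbb{Z}/k\mathbb{Z}$. Replace the edges of the cluster by edges with the function $\psi$ that join the owners of $i$ and $i+2^l$, for all labels $i$ and all $2^l<k$.

The new energy is at most $O(\log N)$ times \eqref{e:star}. Conversely, \eqref{e:star} is at most $k^{-1}\sum_{i,i'}\psi(y_i-y_{i'})$. Expanding $i'-i$ in binary shows that this is at most $O(\log^pN)$ times the new energy. For each $l$, only $O(|X|)$ distinct pairs of vertices occur. We merge parallel edges of the same class by adding their parameters.

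Let $G'$ be the resulting energy, summed over all classes and clusters. It has $\Ot((h')^{-d})$ edges and vertex weights $\Ot(\nu)$. It satisfies
\begin{align}
G'(y)\lp E(P_0y),\quad\text{and}\quad E(P_0y)\lp1+G'(y)\ \text{ if }\|y\|_\infty\le N. \label{e:sparse}
\end{align}

{\em The coarse network.} Choose $0<\sigma\le1$ with $\sigma^{-p}\lp\nu$, such that $G'(\sigma\,\cdot)$ has vertex weights at most $1$. Put $E'(y)=G'(\sigma y)+E_{T'}(y)$. This network is admissible, with vertex weights $O(1)$. If $E'(y)\le1$, then $\|y\|_\infty\le N$, so $E(\sigma P_0y)\lp1$ by \eqref{e:sparse}. Thus (a) holds when $P$ is $\sigma P_0$ divided by a suitable polylogarithm.

If $E(u)\le1$, put $y=\bar u/(\sigma\sqrt\kappa)$. Then $E_{T'}(y)\lp1$ by \eqref{e:poincare}. Also,
\[
G'(\sigma y)\lp E(P_0\bar u/\sqrt\kappa)\lesssim E(u)+\kappa^{-p/2}M(u-P_0\bar u)\lp1.
\]
We divide $y$ by a polylogarithm. Then \eqref{e:poincare} gives (b), with $\gamma\lp\sqrt\kappa$ and $Z\lp\kappa^{p/2}$.
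\end{proof}

\section{Analysis of Algorithm NMG} \label{s:analysis}

Since $\gamma$ is about $\sqrt\kappa$, we can only afford an iteration with substantially fewer than $\gamma^2$ coarse solves. We use an accelerated method. The orthogonality argument follows the conjugate gradient method of Nemirovski and Yudin \cite{NY}, and the exponent \eqref{e:beta} is familiar from optimal methods in uniformly convex spaces \cite{NN}. We need a version in which smoothing steps are cheap and coarse solves are expensive.

\begin{lemma}[Two-level iteration] \label{l:accelerate}
Let $E$ be pure with $m$ edges, and let $(E',P)$ be a $(\gamma,Z)$-coarsening, with $\gamma,Z\geq1$. Suppose that $P$ and $P^T$ can be applied in $O(m)$ FLOPS. Assume \eqref{e:normal}, let $A\geq1$, and put $k_*=\lceil C(A\gamma)^\beta\rceil$. An $8$-direction for $(E,g)$ can be computed with
\begin{itemize}
\item at most $k_*$ computations of $A$-directions for $E'$;
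\item at most $k_*$ minimizations of functions $E'(z)-\ell\cdot z$ to accuracy $\epsilon=1/(10k_*)$, each with gap at most $1$ at $z=0$;
\item $O(m(k_*Z)^C)$ further FLOPS.
\end{itemize}
\end{lemma}
\begin{proof}
Put $\Phi(u)=E(u)-g\cdot u$ and $\rho(u)=-\Phi'(u)$. On the set $\{\Phi\le0\}$, the quantities $E(u)$, $|\Phi(u)|$ and $\|\rho(u)\|_E^*$ are all $O(1)$. Lemma \ref{l:calculus} gives the following descent property on this set.
\begin{align}
\text{If }E(\xi)\le1\text{ and }\rho(u)\cdot\xi=\sigma>0,\text{ a step along }\xi\text{ lowers }\Phi\text{ by}\gtrsim\sigma^{p_-'}. \label{e:descent}
\end{align}
The step length is $c\sigma^{1/(p_--1)}$. Put $\tau=3\gamma/k_*$, and start with $u=0$ and $\ell=z=0$. For $k=1,\ldots,k_*$, do the following.
\begin{enumerate}
\item While $\rho(u)\cdot\xi>\epsilon$ for some $\xi\in\{-u,Pz\}\cup\{r:M(r)\le Z\}$, take the step \eqref{e:descent} along $\xi/(CZ)$. Afterwards, stop if $\Phi(u)\le-1$.
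\item Put $g_k=P^T\rho(u)$. Find an $A$-direction $y$ for $(E',g_k)$, and take the step \eqref{e:descent} along $Py$.
\item Replace $\ell$ by $\ell+\tau g_k$. Let $z$ maximize $\ell\cdot z-E'(z)$ to accuracy $\epsilon$.
\end{enumerate}
The best $r$ in Step 1 is given explicitly by H\"older's inequality. If we stop, then $g\cdot u\ge1+E(u)$, and so $u/\max(1,E(u))$ is an $8$-direction.

Write $\|\cdot\|$ for the dual norm of $E'$, and put $W(\ell)=\max_x(\ell\cdot x-E'(x))$. We claim that $W(\ell)\le1$ throughout. This is true initially, and we argue by induction. While the claim holds, $\|\ell\|\le2$ and hence $E'(z)\lesssim1$. By (a), every $\xi$ in Step 1 then has $\|\xi\|_E\lesssim Z$. Since $\Phi$ can only decrease by $O(1)$, Step 1 takes $O((Z/\epsilon)^{p_-'})$ steps in total. For the same reason, Step 2 gives
\begin{align}
\sum_k\|g_k\|^{p_-'}\lesssim A^{p_-'}. \label{e:budget}
\end{align}

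For any $x$, Lemma \ref{l:calculus} shows that
\[
E'(x)+E'(z)-2E'\left(\tfrac{x+z}2\right)\simeq D_{E'}(z;x-z)\gtrsim\min(t^{p_+},t),\qquad t=\|x-z\|_{E'}.
\]
Comparing with the value $W(\ell)$ at the midpoint, we find
\[
\ell\cdot x-E'(x)\le W(\ell)+\epsilon-c\min(t^{p_+},t).
\]
We add $\tau g_k\cdot x\le\tau g_k\cdot z+\tau\|g_k\|t$ and maximize over $t$. Step 1 ensures that $g_k\cdot z\le\epsilon$, and $\tau\|g_k\|\lesssim\gamma/k_*$ is small. Hence
\[
W(\ell+\tau g_k)\le W(\ell)+2\epsilon+C(\tau\|g_k\|)^{p_+'}.
\]
We sum these inequalities and apply H\"older's inequality to \eqref{e:budget}. Since $1/p_+'-1/p_-'=1-1/\beta$, we obtain
\[
W(\ell)\le\tfrac15+C\left(\tau Ak_*^{1-1/\beta}\right)^{p_+'}=\tfrac15+C\left(3A\gamma k_*^{-1/\beta}\right)^{p_+'}\le1,
\]
if the constant in $k_*$ is large enough. This proves the claim.

Suppose now that the iteration never stops. By \eqref{e:normal}, there is a vector $u^*$ with $E(u^*)\le1$ and $\Phi(u^*)\le-3$. By (b), $u^*=\gamma Py^*+r^*$ with $E'(y^*)\le1$ and $M(r^*)\le Z$. At the end of Step 1, convexity gives
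\[
\gamma g_k\cdot y^*=\rho(u)\cdot(u^*-r^*)\ge\Phi(u)-\Phi(u^*)+\rho(u)\cdot u-\rho(u)\cdot r^*\ge2-2\epsilon\ge1.
\]
After $k_*$ iterations, $W(\ell)\ge\ell\cdot y^*-1\ge\tau k_*/\gamma-1=2$. This contradicts the claim.
\end{proof}

\begin{lemma} \label{l:recursion}
There is a choice of $\kappa\lp1$ with the following property. Let $E$ be an admissible network with $m$ edges, size $\Ot(m)$ and $R(E)\le N^C$. Then an $A$-direction for $E$, with $A\lp1$, can be computed in $\Ot(m)$ FLOPS.
\end{lemma}
\begin{proof}
Let $\mathcal{T}(s)$ bound the cost of an $8$-direction for the pure networks of size at most $s$ that arise in Algorithm NMG. Such a network has $\Ot(s)$ edges, and $\mathcal{T}(s)=0$ for $s<1$.

We build a good coarsening by Lemma \ref{l:small p} or \ref{l:large p}. We then apply Lemma \ref{l:accelerate} to each of the $O(\log N)$ trial normalizations. With $A\lp1$ taken from Lemma \ref{l:eliminate}, we have $k_*\lp\kappa^{\beta/2}$. By Lemma \ref{l:refine}, each coarse minimization requires $\Ot(1)$ $A$-directions for admissible networks with $\Ot(s)$ edges and size $\Ot(s/\kappa)$. By Lemma \ref{l:eliminate}, each of these requires $\Ot(s)$ FLOPS and $O(\log N)$ $8$-directions for a pure network of size $\Ot(s/\kappa)$. For $p>2$, the polylogarithmic bounds of Definition \ref{d:admissible} do not accumulate, because Lemma \ref{l:large p} resets them at each level. Thus there is a number $Q\lp1$, independent of $\kappa$, such that
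\begin{align}
\mathcal{T}(s)\le Q\kappa^Cs+Q\kappa^{\beta/2}\,\mathcal{T}(Qs/\kappa).
\end{align}
Since $\beta<2$, we can choose an integer $4\Theta\le\kappa\lp1$ with $Q^2\kappa^{\beta/2-1}\le1/2$. Induction then gives $\mathcal{T}(s)\le2Q\kappa^Cs=\Ot(s)$. One more application of Lemma \ref{l:eliminate} handles the network $E$ itself.

It remains to check the hypothesis on the radius in Lemma \ref{l:eliminate}. For $p>2$, the mesh edges give $R\lesssim N$ at every level. For $p<2$, coarsening and elimination multiply $1+R$ by $\Ot(1)$. In a coarse minimization, the iterates $z$ satisfy $E'(z)\lesssim1$, and $\epsilon/2\le\theta\le1$. By Lemma \ref{l:calculus}, the rescaled residual networks then have radius $O(\theta^{-1/p}R(E'))\leq NR(E')$. The recursion has depth $O(\log N)$, so $\log R=O(\log^2N)$ throughout.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
The gradient of $J_h$ at $u_0$ has entries of size at most $N^C$. By Lemma \ref{l:fem}, $D_{J_h}(u_0;\delta)\ge N^{-C}\min(\|\delta\|_\infty^p,\|\delta\|_\infty^2)$. Hence the initial gap is at most $N^C$, and so are the nodal values of every $u$ with $J_h(u)\le J_h(u_0)$. For such $u$, the networks $E_u$ of Lemma \ref{l:fem} have radius at most $N^C$, and so do their rescalings.

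We apply Lemma \ref{l:refine} to $h^{p-d}J_h$. It needs $\Ot(1)$ evaluations and $\Ot(1)$ directions. Each of these costs $\Ot(n)$ FLOPS, by Lemma \ref{l:recursion}, or by (S) if $p=2$. There are fewer than $N^2$ calls to (S), (C) and (X), each with fresh random bits, and the probability estimate follows from a union bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:graph}]
Put $p=q'\le2$ and ground one vertex. Scale the demands $g$ at the free vertices so that $\|g\|_\infty=1$. Give every edge the parameters $(\infty,1)$, and let $u^*$ minimize $E(u)-g\cdot u$. The optimal flow is $\chi(\Delta_eu^*)$, and its $\ell_q$ norm is at least $1/m$.

The set where $E(u)-g\cdot u\le0$ is bounded by $N^C$. As in the preceding proof, Lemmas \ref{l:refine} and \ref{l:recursion} therefore minimize this function to any accuracy $N^{-C}$ in $\Ot(m)$ FLOPS. By Lemma \ref{l:calculus} and the H\"older continuity of $\chi$, the flow $\chi(\Delta_eu)$ is then within $N^{-6}$ of the optimal flow on every edge, if $C$ is large enough. We route the remaining demand along a spanning tree. This changes the flow on each edge by at most $2mN^{-6}$, and the resulting flow has the stated accuracy.
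\end{proof}

\section{Conclusions and outlook} \label{s:conclusions}

For problems of $p$-Laplace type, the $\Ot(n)$ complexity of \cite{L23} can be attained with no hypothesis on the solution, for all $1<p<\infty$ and all $d\ge2$. Our estimate concerns the total work of a new algorithm, and it says nothing about the iteration count of Algorithm MGB when its hypotheses fail. Algorithm NMG is randomized, and its polylogarithmic factor is large. We have not implemented it or studied its behavior in floating point arithmetic.

Some cases of interest are not covered. As $p\to1$ or $p\to\infty$, the exponent $\beta$ tends to $2$, so the method does not reach these endpoints or general convex $\Lambda$. For $p<2$ and $\alpha\ge2$, a zero of $\nabla u$ at a single quadrature node invalidates Lemma \ref{l:fem}. We do not know whether an unconditional $\Ot(n)$ bound holds in these cases.

\end{document}
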